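\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\covol}{covol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

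\title[Linear spaces on intersections of quadrics]{Linear spaces on intersections of quadrics over number fields, near the Fano threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The variety of $r$-planes on a general intersection of $R$ quadrics in $\PP^{n-1}$ is Fano when $n>R(r+2)$. We prove the Hasse principle and weak approximation for this variety, over every number field, when $n>R(\sqrt r+2)^2$. As $r\to\infty$ this is asymptotically the whole Fano range.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $K$ be a number field and let $X\subset\PP^{n-1}_K$ be a non-singular complete intersection of $R\geq2$ quadrics. When $R=2$, the Hasse principle for $X$ is due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer~\cite{CSS87} for $n\geq9$, to Heath-Brown~\cite{HB18} for $n=8$, and to Wei~\cite{Wei26} for $n=7$. Munshi~\cite{Mun15} counted the points of bounded height over $\QQ$ for $n\geq11$, and Li, Rydin Myerson and Vishe~\cite{LRV24} did so for $n\geq10$. Molla~\cite{Mol26}, whose paper is our starting point, has extended Munshi's theorem to all $K$. For general $R$, the work of Birch~\cite{Bir62}, Skinner~\cite{Ski97} and Rydin Myerson~\cite{RM18} has been followed by a theorem of Kim and Yeon~\cite{KY26}, who treat $n>4R$ over $\QQ$. This is the limit of square-root cancellation. It is twice the threshold $n>2R$ at which $X$ becomes Fano.

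We show that for linear spaces of large dimension the Fano threshold can be reached asymptotically. Let $F_r(X)$ be the variety of $r$-planes contained in $X$. For general $X$ it is smooth, and its canonical bundle is $\mathcal O(R(r+2)-n)$. If
\begin{equation}\label{eq:fano}
n>R(r+2),
\end{equation}
it is a geometrically integral Fano variety; see Debarre and Manivel~\cite{DM98}. In this range Colliot-Th\'el\`ene's conjecture~\cite{CT03} predicts that its rational points are dense in its Brauer--Manin set.

Two methods are available for this problem. The first applies the circle method to a basis of the linear space, as in the work of Brandes~\cite{Bra14}. There are $n(r+1)$ variables and $R(r+1)(r+2)/2$ equations, so even square-root cancellation would only give $n>2R(r+2)$. The second finds the basis one vector at a time. Leep~\cite{Lee84} used it to produce $r$-planes over $p$-adic and totally imaginary fields when $n\geq(R+1)r+O(R^2)$. Browning, Chan and Rome~\cite{BCR26} used it to prove the Hasse principle and weak approximation for $F_r(X)$ when $R=2$ and $n\geq3r+8$. This method stops for a geometric reason. If $n\leq(R+1)r$, then a general $(r-1)$-plane on a general $X$ lies in no $r$-plane of $X$, even over $\CC$.

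When $R=2$ one can get past this obstacle through Amer's theorem~\cite{Ame76}, which converts a pair of forms into a single form over the field of rational functions. Dietmann~\cite{Die05} has exploited this over $p$-adic fields. The conversion is special to pairs of forms.

\subsection{The result}
We say that a variety $Z$ over $K$ satisfies \emph{weak approximation} if $Z(K)$ is dense in $\prod_vZ(K_v)$. With this convention, weak approximation includes the Hasse principle.

\begin{theorem}\label{thm:main}
Let $R\geq2$, $r\geq0$ and
\[
n>R(\sqrt r+2)^2.
\]
In the space of $R$-tuples of quadratic forms in $n$ variables there is a non-empty Zariski open subset $\cU$, defined over $\QQ$, with the following property. If $K$ is any number field and $X$ is defined by a $K$-point of $\cU$, then $F_r(X)$ satisfies the Hasse principle and weak approximation.
\end{theorem}

The ratio of this bound to~\eqref{eq:fano} is $1+O(r^{-1/2})$, uniformly in $R$. For $r\geq(4R+1)^2$ the theorem enters the range $n\leq(R+1)r$. The main term $Rr$ should be best possible: if $n<R(r+2)$ and $F_r(X)$ has positive dimension, then it is of general type, and the Bombieri--Lang conjecture predicts that its rational points are never Zariski dense.

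If we ask only for existence, and real places play no role, then the same slope $R$ holds for every system, however singular.

\begin{theorem}\label{thm:all}
Let $R\geq2$. Let $k$ be a field of characteristic not $2$ over which every quadratic form in more than $u$ variables has a non-trivial zero. There is $C=C(R,u)$ such that any $R$ quadratic forms over $k$ in $n\geq Rj+Cj^{3/4}$ variables vanish on a common subspace of $k^n$ of dimension $j$.
\end{theorem}

This replaces the coefficient $R+1$ in Leep's bound by $R$. It applies with $u=4$ to $p$-adic fields and to totally imaginary number fields.

\begin{corollary}\label{cor:real}
There is $C'=C'(R)$ such that the following holds for $r\geq1$ and $n\geq Rr+C'r^{3/4}$. If $X$ is as in Theorem~\ref{thm:main}, then $X$ contains an $r$-plane defined over $K$ if and only if it contains one over every real completion of $K$.
\end{corollary}

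Our results have three limitations. Theorem~\ref{thm:main} concerns general $X$ rather than every non-singular $X$. It does not count $r$-planes by height. It also leaves a gap of size about $4R\sqrt r$ above~\eqref{eq:fano}, which is discussed in Section~\ref{sec:why}.

The analytic input is a form of the theorem of Kim and Yeon for very singular systems. For a family $L$ of bilinear forms on $H\times H'$ over an algebraically closed field, put
\[
\nu(L)=\min\{\codim A+\codim A'\},
\]
where $A\subseteq H$ and $A'\subseteq H'$ run over subspaces such that every form in $L$ vanishes on $A\times A'$. This is the non-commutative rank of $L$; see~\cite{FR04}. Let $f=(f_1,\dots,f_\rho)$ be quadratic forms over a field of characteristic zero. Over the algebraic closure, a subspace $L$ of coefficient vectors $\alpha$ gives the family of symmetric bilinear forms attached to $\alpha\cdot f$. We say that $f$ has \emph{large rank} if
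\begin{equation}\label{eq:large}
\nu(L)>4\dim L\qquad\text{for every subspace }L\neq0.
\end{equation}

\begin{theorem}\label{thm:circle}
Let $f$ be a system of $\rho$ quadratic forms of large rank over a number field. Then the variety $Y^\circ$ of zeros of $f$ at which the Jacobian matrix has rank $\rho$ satisfies weak approximation.
\end{theorem}

\subsection{The exchange}
Suppose that we have found a subspace $W$ of dimension $j$ on which the forms $Q_1,\dots,Q_R$ vanish, and that $W$ cannot be enlarged. We give up $k$ dimensions of $W$ and replace them by $k+1$ new ones.

The new vectors are the coefficients of a polynomial $x(t)=x_0+x_1t+\dots+x_kt^k$. We require $x(t)$ to be orthogonal to $W$ for $Q_3,\dots,Q_R$ and for the single form $Q_1+tQ_2$. Thus the first two forms cost hardly more than one. Modulo $W$, such polynomials form a space of dimension $(k+1)(n-Rj)-j$, and there remain about $(R-2)k^2/2$ quadratic equations to solve. If $n-Rj$ is a large multiple of $\sqrt j$, we can choose $k$ of order $\sqrt j$ so that there are more than four variables for each equation. The resulting system is singular, but an explicit degeneration shows that it has large rank.

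When $R=2$ the exchange is a reformulation of Amer's descent. It may also be viewed as a Hecke modification of the orthogonal bundles studied by Ramanan~\cite{Ram81}. The new point is that the other $R-2$ forms can be carried along at a cost of order $\sqrt j$.

\subsection{The real places}
To approximate a given local subspace $W'$ of dimension $j+1$, we must obtain it by an exchange from some local $W$. Over $\RR$ this may be impossible for a given choice of $Q_3,\dots,Q_R$, since one of these forms may be definite on the relevant space. We therefore let the basis of the system vary, and find a suitable basis by an argument of Borsuk--Ulam type.

\subsection{Organisation and conventions}
Section~\ref{sec:prelim} contains algebraic preliminaries. Theorem~\ref{thm:circle} is proved in Sections~\ref{sec:mean} and~\ref{sec:circle}. The variety of exchanges is constructed in Section~\ref{sec:exchange}, and its local points are found in Section~\ref{sec:local}. The proofs are completed in Section~\ref{sec:proofs}.

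Section~\ref{sec:mean} follows the plan of Kim and Yeon~\cite{KY26}, which rests on the method of Eskin, Margulis and Mozes~\cite{EMM98}. Their sublevel estimates use the smoothness of the system, and we replace them by a compactness argument that uses only~\eqref{eq:large}. Apart from standard facts from algebraic geometry, topology, the geometry of numbers and the major arc analysis of the circle method, the only results used without proof are those of Lemma~\ref{lem:quoted}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We identify quadratic forms with symmetric bilinear forms. Let $B=(B_1,\dots,B_R)$ be a system of such forms on a space $V$ of dimension $n$. A subspace $W$ is \emph{isotropic} if every $B_a$ vanishes on $W\times W$. We put
\[
W^\perp=\{y\in V:B_a(y,W)=0\text{ for all }a\}.
\]
Let $G_j(B)$ be the scheme of isotropic subspaces of dimension $j$, so that $F_r(X)=G_{r+1}(B)$. Let $\cA$ be the affine space over $\QQ$ of all systems $B$. For a vector space $E$, we write $E[t]_k$ for the polynomials of degree at most $k$ with coefficients in $E$.

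We use two standard facts, both in characteristic zero.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} On a smooth variety over a local field, any local point can be moved slightly so as to lie in a given Zariski dense open subset. A smooth morphism is open on local points.
\item\label{F2} Let $Z\to P$ be a morphism of varieties with $Z$ smooth and $P$ integral, and let $Z^\circ\subseteq Z$ be open and dense. Over some non-empty open subset of $P$, the morphism is smooth and $Z^\circ$ is dense in every fibre.
\end{enumerate}

\begin{lemma}\label{lem:quoted}
A system of $s$ quadratic forms in $N$ variables has a non-trivial zero in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The field is as in Theorem~\ref{thm:all} and $N>us(s+1)/2$. In particular, $N>2s(s+1)$ suffices over $\CC$ and over finite extensions of $\QQ_p$.
\item The field is a finite extension of $\QQ_p$ whose residue field has more than $(2s)^s$ elements, and $N>4s$.
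\end{enumerate}
\end{lemma}

Part~(i) is due to Leep~\cite{Lee84} and part~(ii) to Heath-Brown~\cite{HB10}.

\subsection{Non-commutative rank}
The triples $(L,A,A')$ of given dimensions that violate~\eqref{eq:large} form a closed subscheme of a product of Grassmannians. Hence large rank is an open condition in families, and it is unaffected by extending the ground field. It implies that the forms $f_i$ are linearly independent and that there are more than $4\rho$ variables.

\begin{lemma}\label{lem:rank}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $H=\bigoplus H_i$ and $H'=\bigoplus H_i'$, and that the forms in $L$ vanish on $H_i\times H_l'$ for $i\neq l$. If $L_i$ is the restriction of $L$ to $H_i\times H_i'$, then $\nu(L)\geq\sum_i\nu(L_i)$.
\item A space $L$ of $\kappa\times\kappa$ matrices has $\nu(L)\geq\kappa^{-1}\dim L$.
\item Let $L\neq0$ be a space of linear forms $\lambda$ on the polynomials of degree at most $2\kappa-2$. The bilinear forms $(p,p')\mapsto\lambda(pp')$ on polynomials of degree less than $\kappa$ have $\nu(L)>\frac12\dim L$.
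\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $L$ vanishes on $A\times A'$, and put $c=\codim A+\codim A'$.

(i) It suffices to treat two summands. Then $L_1$ vanishes on $(A\cap H_1)\times\mathrm{pr}_1A'$, and $L_2$ vanishes on $\mathrm{pr}_2A\times(A'\cap H_2')$. The four codimensions add up to $c$.

(ii) We have $\dim L\leq\kappa^2-\dim A\dim A'\leq\kappa c$.

(iii) If $A$ or $A'$ is zero, then $c\geq\kappa>\frac12\dim L$. Otherwise the products $pp'$ with $p\in A$ and $p'\in A'$ have at least $\dim A+\dim A'-1$ different degrees, so that $\dim L\leq c$.
\end{proof}

\subsection{Amer's descent}
The next lemma is the inductive step in Amer's theorem~\cite{Ame76}. We include its proof. Put $B_{(t)}=B_1+tB_2$.

\begin{lemma}\label{lem:amer}
Let $B_1,B_2$ be symmetric bilinear forms on a space $U$ in characteristic zero, vanishing on a subspace $W$ of dimension $j$. Suppose that $x\in U[t]\setminus W[t]$ satisfies $B_{(t)}(x,W)=0$ and $B_{(t)}(x,x)=0$. Then $B_1$ and $B_2$ vanish on a subspace of $U$ of dimension $j+1$.
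\end{lemma}

\begin{proof}
We use induction on the degree $k$ of $x=\sum x_it^i$, the case $k=0$ being clear. We may assume that $y=x_k$ does not lie in $W$. The leading coefficients of the two identities give
\[
B_2(y,W)=0,\qquad B_2(y,y)=0,\qquad c+2B_2(x_{k-1},y)=0,
\]
where $c=B_1(y,y)$. Hence $B_{(t)}(x,y)$ equals $\frac12ct^k$ plus terms of lower degree. Let $\psi$ be the restriction of $B_1(y,\cdot)$ to $W$.

Suppose first that $\psi=0$. If $c=0$, we take $W+\langle y\rangle$. If $c\neq0$, the reflection in $y$ for the form $B_{(t)}$ fixes $W$. It sends $x$ to $x-2c^{-1}B_{(t)}(x,y)y$, which has smaller degree.

Suppose now that $\psi(w)=1$ for some $w\in W$. By adding a multiple of $wt^k$ to $x$ we may arrange that $c=0$. Then both forms vanish on $W_1=\ker\psi+\langle y\rangle$, which has dimension $j$. For the form $B_{(t)}$, the vector $x'=x-B_{(t)}(x,y)w$ is isotropic, and it is orthogonal to $W_1$ and to $w$. It does not lie in $W_1[t]$, for otherwise orthogonality to $w$ would put it in $W[t]$. We apply the induction hypothesis to $W_1$ and $x'-yt^k$.
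\end{proof}

\section{A mean value estimate}\label{sec:mean}

In this section $f$ is a system of $\rho$ integral quadratic forms in $N$ variables, of large rank. Write $\alpha\cdot f(x)=\frac12x^tM(\alpha)x$ with $M(\alpha)$ symmetric. Put
\[
s=\frac2{4+1/\rho}<\frac12,\qquad\mu=sN-2\rho.
\]
By~\eqref{eq:large} we have $s\nu(L)\geq2\dim L$ for every $L$, and in particular $\mu\geq0$. Define linear maps of $\RR^N\times\RR^N$ by
\[
a_P(h,z)=(P^{-1}h,Pz),\qquad u(\alpha)(h,z)=(h,z+M(\alpha)h).
\]
They satisfy $a_Pu(\alpha)=u(P^2\alpha)a_P$. Put $\Lambda_\alpha(P)=a_Pu(\alpha)\ZZ^{2N}$. For a lattice $\Lambda$, let $\phi(\Lambda)$ be the maximum of $\covol(\Delta)^{-1}$ over its sublattices $\Delta$ of all ranks, where $\covol(0)=1$.

\begin{proposition}\label{prop:moment}
For $P\geq1$ and $\varepsilon>0$ we have
\[
\int_{[0,1]^\rho}\phi(\Lambda_\alpha(P))^s\,d\alpha\ll_\varepsilon P^{\mu+\varepsilon}.
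\]
\end{proposition}

\subsection{Split subspaces}
For a subspace $E\subseteq\RR^{2N}$ and an invertible linear map $g$, let $J(g,E)$ be the factor by which $g$ multiplies volumes in $E$. Call $E$ \emph{split} if $E=A\times C$ with $A,C\subseteq\RR^N$. In this case put
\[
L_E=\{\beta\in\RR^\rho:M(\beta)A\subseteq C\}.
\]
The forms in $L_E$ vanish on the product of $A$ with the Euclidean complement of $C$. Hence $s(N-\dim A+\dim C)\geq2\dim L_E$, and for $T\geq1$ we have
\begin{equation}\label{eq:split}
J(a_T,E)^{-s}=T^{s(\dim A-\dim C)}\leq T^{sN-2\dim L_E}.
\end{equation}
The subspace $u(\beta)E$ projects onto $A$ and meets $0\times\RR^N$ in $0\times C$. Thus if it too is split, then $u(\beta)E=E$ and $\beta\in L_E$.

Fix a metric on each Grassmannian. Let $T\geq2$ be an integer and put $\cD=T^{-2}\ZZ^\rho\cap[0,1)^\rho$. Given $\eta>0$, call $\beta\in\cD$ \emph{good for $E$} if $u(\gamma)E$ is within $\eta$ of a split subspace for some $\gamma\in\beta+[0,T^{-2}]^\rho$.

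\begin{lemma}\label{lem:good}
There are $C_1\geq1$, independent of $T$, and $\eta=\eta(T)>0$ such that every subspace $E$ satisfies
\[
T^{-2\rho}\sum_{\beta\textup{ good for }E}J(a_Tu(\beta),E)^{-s}\leq C_1T^\mu.
\]
\end{lemma}

\begin{proof}
Consider first a subspace $E_0$ and a non-empty set $\mathcal G\subseteq\cD$ with the following property: for each $\beta\in\mathcal G$, the subspace $u(\gamma_\beta)E_0$ is split for some $\gamma_\beta\in\beta+[0,T^{-2}]^\rho$. By the remark above, these split subspaces are all equal, say to $F$, and the points $\gamma_\beta$ lie in one translate of $L_F$. Hence $\#\mathcal G\ll T^{2\dim L_F}$. Moreover
\[
a_Tu(\beta)=u\bigl(T^2(\beta-\gamma_\beta)\bigr)\,a_T\,u(\gamma_\beta),
\]
so that $J(a_Tu(\beta),E_0)\asymp J(a_T,F)$. By~\eqref{eq:split},
\[
T^{-2\rho}\sum_{\beta\in\mathcal G}J(a_Tu(\beta),E_0)^{-s}\leq C_0T^\mu,
\]
with $C_0\geq1$ independent of $T$.

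Put $C_1=2C_0$. If the lemma failed, there would be counterexamples $E_i$ with $\eta_i\to0$. On passing to a subsequence, they converge to some $E_0$ and have the same set $\mathcal G$ of good elements. Then $E_0$ and $\mathcal G$ have the property above, and the continuity of $J$ gives a contradiction.
\end{proof}

\begin{lemma}\label{lem:local}
For every $\varepsilon>0$ there is an integer $T_1\geq2$ such that every subspace $E$ satisfies
\[
T_1^{-2\rho}\sum_{\alpha\in T_1^{-2}\ZZ^\rho\cap[0,1)^\rho}J(a_{T_1}u(\alpha),E)^{-s}\leq\frac{T_1^{\mu+\varepsilon}}{2N+1}.
\]
\end{lemma}

\begin{proof}
Fix $T$ with $C_1\leq T^{\varepsilon/2}$, and take $\eta$ from Lemma~\ref{lem:good}. We first claim that there is $b=b(T)$ such that, for any subspace $F$, the subspace $a_T^iF$ is within $\eta$ of a split one for all but at most $b$ integers $i$.

Choose an orthonormal basis $(h_l,z_l)$ of $F$ that diagonalises the form $|h|^2$. The $h_l$ are then pairwise orthogonal, and so are the $z_l$. The vectors $(T^{-i}h_l,T^iz_l)$ form an orthogonal basis of $a_T^iF$. Given $\eta'>0$, one component of each of them is at most $\eta'$ times the other in length, except for boundedly many $i$. Deleting the smaller components gives a split subspace, which is within $\eta$ of $a_T^iF$ if $\eta'$ is small. This proves the claim.

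Take $T_1=T^m$. Each $\alpha$ in the sum is uniquely of the form $\sum_{i=1}^mT^{-2(i-1)}\beta_i$ with $\beta_i\in\cD$. With $g_i=a_Tu(\beta_i)$ and $E_i=g_i\cdots g_1E$, we have
\begin{equation}\label{eq:digits}
a_{T_1}u(\alpha)=g_m\cdots g_1,\qquad J(a_{T_1}u(\alpha),E)=\prod_{i=1}^mJ(g_i,E_{i-1}).
\end{equation}
The point $\gamma_i=\sum_{l\geq i}T^{-2(l-i)}\beta_l$ lies in $\beta_i+[0,T^{-2}]^\rho$, and $u(\gamma_i)E_{i-1}=a_T^{i-1}u(\alpha)E$. By the claim, $\beta_i$ is good for $E_{i-1}$ for all $i$ outside a set of at most $b$ indices.

Fix this exceptional set, and average over $\beta_m,\dots,\beta_1$ in turn. A good step contributes a factor at most $C_1T^\mu$, and an exceptional step a factor $O_T(1)$. The average in the lemma is therefore $O_T(m^b(C_1T^\mu)^m)$. This suffices when $m$ is large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:moment}}
Let $g$ run over the maps $a_{T_1}u(\alpha)$ of Lemma~\ref{lem:local}. Choose $\omega\geq1$ with $\omega^{-1}\leq J(g,E)\leq\omega$ for all such $g$ and all $E$. Put $\tau=(2\omega^2)^{-1}$. For a primitive sublattice $\Delta$ of rank $e$ in a lattice $\Lambda\subset\RR^{2N}$, put
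\[
\theta(\Delta)=\tau^{e(2N-e)}\covol(\Delta)^{-1},\qquad\Theta(\Lambda)=\max_\Delta\theta(\Delta).
\]
Then $\Theta\asymp_\varepsilon\phi$. Call $\Delta$ \emph{relevant} if $\theta(\Delta)\geq\omega^{-2}\Theta(\Lambda)$. The maximum $\Theta(g\Lambda)$ is attained at $g\Delta$ for some relevant $\Delta$.

The relevant sublattices form a chain. Indeed, suppose that $\Delta$ and $\Delta'$ are relevant and that neither contains the other. Let $\Delta_0$ be their intersection and $\Delta_1$ the saturation of their sum. We have
\[
\covol(\Delta_0)\covol(\Delta_1)\leq\covol(\Delta)\covol(\Delta'),
\]
and the sum of the exponents of $\tau$ is smaller by at least $2$ for $\Delta_0,\Delta_1$ than for $\Delta,\Delta'$. Hence $\theta(\Delta_0)\theta(\Delta_1)\geq\tau^{-2}\omega^{-4}\Theta(\Lambda)^2=4\Theta(\Lambda)^2$, which is impossible.

There are thus at most $2N+1$ relevant sublattices. By Lemma~\ref{lem:local}, the average of $\Theta(g\Lambda)^s$ over $g$ is at most $T_1^{\mu+\varepsilon}\Theta(\Lambda)^s$. We iterate this $l$ times, starting from $\ZZ^{2N}$ and multiplying the maps as in~\eqref{eq:digits}. It follows that $\phi(\Lambda_\alpha(T_1^l))^s$ has average $O_\varepsilon(T_1^{l(\mu+\varepsilon)})$ over $\alpha\in T_1^{-2l}\ZZ^\rho\cap[0,1)^\rho$. Finally, $\phi$ changes by a bounded factor when $\alpha$ moves by $O(T_1^{-2l})$ and $T_1^l$ is replaced by any $P\in[T_1^l,T_1^{l+1}]$.\qed

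\section{The circle method}\label{sec:circle}

We keep the notation of Section~\ref{sec:mean}. Fix a non-zero weight $w\in C_c^\infty(\RR^N)$ with $w\geq0$, a positive integer $D$ and $\xi\in\ZZ^N$. Put
\[
S(\alpha)=\sum_{x\equiv\xi\bmod D}w(x/P)\,e(\alpha\cdot f(x)).
\]
The integral of $S$ over $\RR^\rho/\ZZ^\rho$ is a weighted count of the zeros of $f$.

\begin{proposition}\label{prop:asymptotic}
There is $\delta_0>0$ such that
\[
\int_{\RR^\rho/\ZZ^\rho}S(\alpha)\,d\alpha=\mathfrak S\mathfrak JP^{N-2\rho}+O(P^{N-2\rho-\delta_0}),
\]
where the singular series $\mathfrak S$ and the singular integral $\mathfrak J$ converge absolutely.
\end{proposition}

\begin{proof}
Let $\mathfrak M(Q)$ be the set of $\alpha$ with $|\alpha-a/q|\leq QP^{-2}$ for some $q\leq Q$ and $a\in\ZZ^\rho$. We take $Q=P^\vartheta$, where $\vartheta=1/(2\rho+4)$.

\emph{The minor arcs.} Detect the congruence with additive characters, square, and apply Poisson summation. This gives
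\[
|S(\alpha)|^2\ll P^N\sum_{|h|\ll P}\ \sum_{z\in\ZZ^N}\bigl(1+P|M(\alpha)h+z|\bigr)^{-2N-1}.
\]
Let $\lambda_1\leq\dots\leq\lambda_{2N}$ be the successive minima of $\Lambda=\Lambda_\alpha(P)$. Then $\phi(\Lambda)\asymp\prod_i\max(1,\lambda_i^{-1})$, and a ball of radius $Y\geq1$ about the origin contains $O(Y^{2N}\phi(\Lambda))$ points of $\Lambda$. Hence
\begin{equation}\label{eq:weyl}
|S(\alpha)|\ll P^{N/2}\phi(\Lambda_\alpha(P))^{1/2}.
\end{equation}

Put $\delta=\vartheta/(N+1)$, and suppose that $\phi(\Lambda)>P^{N-\delta}$. We have $\lambda_1\geq P^{-1}$. We also have $\lambda_{N+1}\geq1$, because the symplectic lattice $\Lambda$ is isometric to its dual. Therefore $\lambda_N\ll P^{\delta-1}$, and there are $N$ independent integer vectors $(h_i,z_i)$ with
\[
|h_i|\ll P^\delta,\qquad|M(\alpha)h_i+z_i|\ll P^{\delta-2}.
\]
The $h_i$ are independent for large $P$. Otherwise they would satisfy an integral relation with coefficients $O(P^{N\delta})$, and the $z_i$ would satisfy the same relation. Multiplying by the adjugate of the matrix $(h_1,\dots,h_N)$, we find a positive integer $q_0\ll P^{N\delta}$ such that $q_0M(\alpha)$ is within $O(P^{N\delta-2})$ of an integer matrix. The map $\alpha\mapsto M(\alpha)$ has a rational left inverse, so $\alpha\in\mathfrak M(Q)$ for large $P$.

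Outside $\mathfrak M(Q)$ we thus have $\phi^{1/2}\leq P^{(N-\delta)(1/2-s)}\phi^s$. By~\eqref{eq:weyl} and Proposition~\ref{prop:moment},
\begin{equation}\label{eq:minor}
\int_{\alpha\notin\mathfrak M(Q)}|S(\alpha)|\,d\alpha\ll P^{N-2\rho-\delta(1/2-s)+\varepsilon}.
\end{equation}

\emph{The major arcs.} For $\gcd(a,q)=1$ put
\[
S_{q,a}=(qD)^{-N}\sum_{\substack{y\bmod qD\\ y\equiv\xi\bmod D}}e\bigl(a\cdot f(y)/q\bigr),\qquad I(\beta)=\int_{\RR^N}w(y)e(\beta\cdot f(y))\,dy.
\]
For $q\leq2Q$ and $|\beta|\leq2Q$, splitting $x$ into residue classes gives
\[
S(a/q+\beta P^{-2})=P^N\bigl(S_{q,a}I(\beta)+O(Q^2/P)\bigr).
\]
The arcs of $\mathfrak M(2Q)$ are disjoint, and the error term integrates over them to $O(P^{N-2\rho}Q^{-1})$. As in~\cite{RM18} and~\cite{KY26}, we now feed this back into~\eqref{eq:minor}. Integrating over $\mathfrak M(2Q)\setminus\mathfrak M(Q)$, we obtain
\[
\sum_{q,a}\int_{Q<\max(q,|\beta|)\leq2Q}|S_{q,a}I(\beta)|\,d\beta\ll Q^{-\delta_1}
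\]
for some $\delta_1>0$ and all large $Q$. Since $S_{1,0}$ and $I(0)$ are non-zero, both $\mathfrak S=\sum_{q,a}S_{q,a}$ and $\mathfrak J=\int I(\beta)\,d\beta$ converge absolutely. The same bound allows us to complete the contribution of $\mathfrak M(Q)$ with a power saving.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Restrict scalars to $\QQ$. Over $\overline\QQ$ the new system is the direct sum of the conjugates of $f$. If $L\neq0$ is a space of coefficient vectors, with projections $L_\sigma$ to the summands, then Lemma~\ref{lem:rank}(i) gives
\[
\nu(L)\geq\sum_\sigma\nu(L_\sigma)>4\sum_\sigma\dim L_\sigma\geq4\dim L.
\]
So we may assume that $f$ has coefficients in $\ZZ$.

Let $x_v\in Y^\circ(\QQ_v)$ be given for all $v$, and let $\Sigma$ be a finite set of primes. After scaling all the $x_v$ by one integer, we may assume that $x_p$ is integral for $p\in\Sigma$. Take $D=\prod_{p\in\Sigma}p^l$ with $l$ large, and $\xi\equiv x_p\bmod p^l$ for $p\in\Sigma$. Take $w$ positive at $x_\infty$ and supported in a small neighbourhood of it, on which the Jacobian has rank $\rho$.

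The integral $\mathfrak J$ is the real density of zeros, so it is positive. The series $\mathfrak S$ is an absolutely convergent product of $p$-adic densities. Each of these is positive by Hensel's lemma, applied to a multiple of $x_p$ when $p\notin\Sigma$. For a large integer $P\equiv1\bmod D$, Proposition~\ref{prop:asymptotic} therefore yields a zero $x$ such that $x/P\in Y^\circ(\QQ)$ is close to $x_v$ for every $v\in\Sigma\cup\{\infty\}$.
\end{proof}

\begin{remark}
A non-singular complete intersection of $R$ quadrics in $n>4R$ variables has large rank. Indeed, by Bertini's theorem a general member of an $e$-dimensional subsystem has rank at least $n-R+e>4e$. After restriction of scalars, Proposition~\ref{prop:asymptotic} thus applies to the varieties considered in~\cite{Mol26} and~\cite{KY26}.
\end{remark}

\section{The variety of exchanges}\label{sec:exchange}

From now on $R$, $r$ and $n$ are as in Theorem~\ref{thm:main}. We fix $0\leq j\leq r$ and study the passage from isotropic subspaces of dimension $j$ to those of dimension $j+1$.

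\subsection{The size of the exchange}
Put $d=n-Rj$, so that $d>4R\sqrt j+4R$. If $j<d-4R$ we put $k=0$. Otherwise we put
\[
\kappa=\lceil j/d\rceil,\qquad k=2\kappa-1,\qquad\ell=(R-2)(12\kappa+6)+32.
\]

\begin{lemma}\label{lem:numerics}
If $k>0$, then
\[
d>\ell,\qquad\ell\kappa+k\leq j\leq\kappa d,\qquad d-5R>R^2(k+2).
\]
\end{lemma}

\begin{proof}
We have $j\geq d-4R>4R\sqrt j$ and $j>(\kappa-1)d$. Hence $\sqrt j>4R\max(1,\kappa-1)$. With $\kappa'=\max(\kappa,2)$ this gives $d>8R^2\kappa'+4R$, and the last assertion follows. Next,
\[
\ell+2\leq12(R-2)\kappa'+6R+22\leq4R^2\kappa'+2R<d/2,
\]
where the middle inequality holds because $\kappa'\geq2$ and $8R^2-28R+26>0$. Finally $j\geq\max(d-4R,(\kappa-1)d)\geq\kappa d/2>(\ell+2)\kappa$.
\end{proof}

\subsection{The correspondence}
Let $\cP$ be the variety of triples $(B,g,W)$ with $B\in\cA$, $g\in\GL_R$ and $W\in G_j(B)$. The matrix $g$ selects a basis of the system. Whenever it is present, we write $B_1,\dots,B_R$ for the components of $gB$.

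Let $\cZ$ be the variety of quadruples $(B,g,W,W')$ with $(B,g,W)\in\cP$ and $W'\in G_{j+1}(B)$, subject to
\begin{equation}\label{eq:Z}
\dim(W\cap W')=j-k,\qquad B_a(W,W')=0\quad(3\leq a\leq R).
\end{equation}
Let $\pi:\cZ\to\cP$ be the projection. The triples $(g,W,W')$ with $\dim(W\cap W')=j-k$ form a homogeneous space under $\GL_R\times\GL_n$, and the conditions on $B$ are linear. So $\cZ$ is a vector bundle over this space. In particular it is smooth and geometrically integral, and the same is true of $\cP$.

Fix a point $(B,g,W)$ of $\cP$, and let $Z$ be the fibre of $\pi$ above it. Let $H$ be the space of $x=\sum x_it^i\in(V/W)[t]_k$ such that
\[
B_{(t)}(x,W)=0,\qquad B_a(x,W)=0\quad(3\leq a\leq R).
\]
These are $(k+2)j+(R-2)(k+1)j$ linear conditions, so
\[
\dim H\geq N:=(k+1)d-j.
\]
The following expressions are well-defined quadratic forms on $H$:
\begin{equation}\label{eq:system}
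\text{the coefficients of }B_{(t)}(x,x),\qquad B_a(x_i,x_l)\quad(3\leq a\leq R,\ 0\leq i\leq l\leq k).
\end{equation}
Their number is
\[
\rho=2k+2+\tfrac12(R-2)(k+1)(k+2).
\]
For $x\in H$, let $\varphi(t)$ be the restriction of $B_2(x(t),\cdot)$ to $W$. The restriction of $B_1(x(t),\cdot)$ is then $-t\varphi(t)$, so $\varphi(t)=\varphi_0+\dots+\varphi_{k-1}t^{k-1}$. We call $x$ \emph{regular} if $x\neq0$ and $\varphi_0,\dots,\varphi_{k-1}$ are linearly independent. In that case $x_0,\dots,x_k$ are independent, as one sees by pairing a relation with $W$ under $B_2$ and $B_1$.

\begin{lemma}\label{lem:exchange}
The variety in $\PP(H)$ of regular zeros of~\eqref{eq:system} is isomorphic to an open subset $Z^*$ of $Z$. The sets $Z^*$ are the fibres of an open subset $\cZ^*$ of $\cZ$.
\end{lemma}

\begin{proof}
Let $x$ be a regular zero. Put $W_0=\bigcap_l\ker\varphi_l$, which has dimension $j-k$. Lift $x$ to $V[t]_k$, and consider the symmetric polynomials $\Gamma_a(t,t')=B_a(x(t),x(t'))$ for $a=1,2$.

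Suppose that the lift is changed by $w\in W[t]_k$, and put $c(t,t')=\varphi(t)(w(t'))$. Then $\Gamma_2$ changes by $c(t,t')+c(t',t)$, and $\Gamma_1$ changes by $-tc(t,t')-t'c(t',t)$. Hence $\Gamma_1+t'\Gamma_2$ changes by
\[
(t'-t)\,c(t,t').
\]
By regularity, $c$ can be any polynomial of bidegree at most $(k-1,k)$, and it determines $w$ modulo $W_0$. Now $\Gamma_1+t'\Gamma_2$ has bidegree at most $(k,k+1)$, and it vanishes when $t'=t$. There is therefore a lift, unique modulo $W_0$, for which $\Gamma_1+t'\Gamma_2=0$. By symmetry $\Gamma_1+t\Gamma_2=0$ as well, so that $\Gamma_1=\Gamma_2=0$. For this lift,
\[
W'=W_0+\langle x_0,\dots,x_k\rangle
\]
is isotropic of dimension $j+1$ and satisfies~\eqref{eq:Z}.

Conversely, let $W'\in Z$ and put $W_0=W\cap W'$. The form $B_{(t)}$ gives a linear map
\[
(W'/W_0)[t]_k\longrightarrow(W/W_0)^\vee[t]_{k+1}
\]
from a space of dimension $(k+1)^2$ to one of dimension $(k+1)^2-1$. Its kernel consists of zeros of~\eqref{eq:system}. Let $\cZ^*$ be the open set where this kernel is a line spanned by a regular $x$. By the uniqueness of the lift, the construction above recovers $W'$ from this $x$.

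It remains to check that every $W'$ constructed above lies in $Z^*$. The pairing $B_2$ between $W'/W_0$ and $W/W_0$ has rank $k$, so the kernel of $B_{(t)}$ over the field of rational functions is spanned by $x$. Since $x_0,\dots,x_k$ are independent, the only polynomial multiples of $x$ of degree at most $k$ are scalar multiples. Both constructions are algebraic, also in families.
\end{proof}

\subsection{A degenerate system}
Let $\cZ^\circ\subseteq\cZ^*$ be the open set on which $\dim H=N$, the system~\eqref{eq:system} has large rank, and its Jacobian at the corresponding zero $x$ has rank $\rho$.

\begin{proposition}\label{prop:model}
The set $\cZ^\circ$ is non-empty. Consequently $N>4\rho$ and $\pi$ is dominant.
\end{proposition}

\begin{proof}
Where $\dim H=N$, the spaces $H$ form a vector bundle, and the zeros with Jacobian of rank $\rho$ form a smooth scheme over $\cP$. So the second assertion follows from the first. We construct a point of $\cZ^\circ$ over $\overline\QQ$, with $g=1$.

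Suppose that $k=0$. Choose the pairings between $V/W$ and $W$ generically. Then $H=W^\perp/W$ has dimension $N=d-j>4R$, and~\eqref{eq:system} may be any system of $R$ forms on $H$. Take diagonal forms whose coefficient matrix has no vanishing $R\times R$ minor. Every non-zero solution has Jacobian of rank $R$. A subsystem $L\neq0$ involves at least $N-R+\dim L>4\dim L$ of the variables, so the rank is large by Lemma~\ref{lem:rank}(i).

Now suppose that $k>0$.

\emph{Step 1: the pairings with $W$.} By Lemma~\ref{lem:numerics} there are integers $k_1,\dots,k_d\in[0,k]$ with sum $j$ such that $k_1=\dots=k_\ell=\kappa$ and $k_{\ell+1}=k$. Let $V$ have the basis
\[
e_{m,l}\ \ (0\leq l\leq k_m),\qquad w_{m,l}\ \ (1\leq l\leq k_m),\qquad v_{a,m,l}\ \ (3\leq a\leq R,\ 1\leq l\leq k_m),
\]
where $1\leq m\leq d$. These are $(j+d)+j+(R-2)j=n$ vectors. Let $W$ be spanned by the $w_{m,l}$. Put
\[
B_1(e_{m,l},w_{m,l})=-1,\qquad B_2(e_{m,l-1},w_{m,l})=1,\qquad B_a(v_{a,m,l},w_{m,l})=1.
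\]
All pairings of basis vectors that are not specified here or in Step~2 are zero, up to symmetry. The elements of $H$ are then exactly the polynomials
\[
x(t)=\sum_{m=1}^dp_m(t)e_m(t),\qquad e_m(t)=\sum_{l=0}^{k_m}e_{m,l}t^l,\qquad\deg p_m\leq k-k_m.
\]
Thus $\dim H=\sum_m(k-k_m+1)=N$. For $m\leq\ell$ we have $p_m=\sum_{i<\kappa}p_{m,i}t^i$.

\emph{Step 2: the quadratic forms.} A linear combination of the forms~\eqref{eq:system} can be written as
\begin{equation}\label{eq:combination}
\lambda\bigl(B_{(t)}(x,x)\bigr)+\sum_{a\geq3}\ \sum_{0\leq i,l\leq k}A^{(a)}_{i,l}B_a(x_i,x_l).
\end{equation}
Here $\lambda$ is a linear form on polynomials of degree at most $4\kappa-1$, and each $A^{(a)}$ is a symmetric $2\kappa\times2\kappa$ matrix. We divide the indices $m\leq\ell$ into $\ell/2$ pairs $(m,m')$ and give each pair a \emph{type}.

For each $a\geq3$ and each $(b,b')\in\{(0,0),(0,\kappa),(\kappa,\kappa)\}$ we take $2\kappa+1$ pairs of type $(a,b,b')$. For such a pair we put $B_a(e_{m,b},e_{m',b'})=1$. Its contribution to~\eqref{eq:combination} is
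\[
2\sum_{0\leq i,l<\kappa}A^{(a)}_{i+b,l+b'}\,p_{m,i}\,p_{m',l}.
\]

For each $b\in\{0,\kappa,2\kappa,2\kappa+1\}$ we take four pairs of type $b$. In the four cases we give the value $1$ to
\[
B_1(e_{m,0},e_{m',0}),\quad B_1(e_{m,0},e_{m',\kappa}),\quad B_1(e_{m,\kappa},e_{m',\kappa}),\quad B_2(e_{m,\kappa},e_{m',\kappa})
\]
respectively. Then $B_{(t)}(e_m(t),e_{m'}(t))=t^b$, and the pair contributes $2\lambda(t^bp_mp_{m'})$.

This uses $3(R-2)(2\kappa+1)+16=\ell/2$ pairs. Each type sees one part of the coefficient vector $(\lambda,A)$. This part is either a $\kappa\times\kappa$ block of some $A^{(a)}$, or the restriction of $\lambda$ to the span of $t^b,\dots,t^{b+2\kappa-2}$. Together the parts determine $(\lambda,A)$.

\emph{Step 3: the rank.} Let $L\neq0$ be a space of coefficient vectors. Suppose that its image in the part seen by a given type has dimension $e>0$. Each pair $(m,m')$ gives two blocks in the sense of Lemma~\ref{lem:rank}(i), one the transpose of the other. By parts~(ii) and~(iii) of that lemma, the blocks of this type contribute at least $2(2\kappa+1)e/\kappa$ to $\nu(L)$ for a type $(a,b,b')$, and more than $8\cdot e/2$ for a type $b$. In both cases the contribution exceeds $4e$. The numbers $e$ have sum at least $\dim L$, so $\nu(L)>4\dim L$.

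\emph{Step 4: a zero.} Take $p_{m'}=0$ in every pair. Then $x$ is a zero of~\eqref{eq:system}. In each type $(a,b,b')$, let the $p_m$ include $1,t,\dots,t^{\kappa-1}$. In each type $b$, let them include $1$ and $t^{\kappa-1}$. If the derivatives of~\eqref{eq:combination} with respect to all the $p_{m'}$ vanish at $x$, then every part of $(\lambda,A)$ is zero. So the Jacobian has rank $\rho$. Finally take $p_{\ell+1}=1$. Then $\varphi_i(w_{\ell+1,l+1})=\delta_{il}$ for $0\leq i,l<k$, so $x$ is regular.
\end{proof}

\section{Local points}\label{sec:local}

Suppose for the moment that $k>0$, so that $d-j\leq4R$. For a general pair $(B,W)$, the map $V/W\to(W^\vee)^R$ given by the forms has maximal rank. Its kernel $W^\perp/W$ then has dimension $\max(0,d-j)$. The same argument applies to isotropic subspaces $W'$ of dimension $j+1$. Thus the conditions
\begin{equation}\label{eq:perp}
\dim W^\perp\leq j+4R,\qquad\dim W'^\perp\leq j+4R
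\end{equation}
define dense open subsets of the varieties of pairs $(B,W)$ and $(B,W')$. When $k=0$ we regard~\eqref{eq:perp} as imposing no condition.

\subsection{Exchanges starting from a given subspace}

\begin{lemma}\label{lem:from}
Let $v$ be a finite place of $K$ whose residue field has more than $(2\rho)^\rho$ elements. If $(B,g,W)\in\cP(K_v)$ and $W$ satisfies~\eqref{eq:perp}, then the fibre $Z$ has a $K_v$-point.
\end{lemma}

\begin{proof}
Since $\dim H\geq N>4\rho$, Lemma~\ref{lem:quoted}(ii) gives a non-zero solution $x$ of~\eqref{eq:system} over $K_v$. It need not be regular. However, $B_3,\dots,B_R$ vanish on $U=W+\langle x_0,\dots,x_k\rangle$, and Lemma~\ref{lem:amer} gives an isotropic $W'\subseteq U$ of dimension $j+1$. This satisfies the second condition in~\eqref{eq:Z}, and $W_0=W\cap W'$ has dimension at least $j-k$. It suffices to show that this dimension can be lowered by one whenever it exceeds $j-k$. We may therefore assume that $k>0$.

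Let $T$ be the space of $y\in V$ such that
\[
B_a(y,W')=0\quad(a\neq2),\qquad B_a(y,W)=0\quad(a\geq3).
\]
It has codimension at most $(R-1)(j+1)+(R-2)k$. By~\eqref{eq:perp} we have $\dim W_0^\perp\leq j+4R+Rk$. A complement of $T\cap W_0^\perp$ in $T$ therefore has dimension greater than $d-5R-2Rk$, and this exceeds $2R^2$ by Lemma~\ref{lem:numerics}. By Lemma~\ref{lem:quoted}(i), the complement contains $y\neq0$ with $B_a(y,y)=0$ for all $a\neq2$.

Since $y\notin W_0^\perp$, the form $B_2(y,\cdot)$ is non-zero on $W_0$. By adding an element of $W_0$ to $y$ we can also arrange that $B_2(y,y)=0$. Then
\[
W''=\{z\in W':B_2(y,z)=0\}+\langle y\rangle
\]
is isotropic of dimension $j+1$, and $B_a(W,W'')=0$ for $a\geq3$. If an element $z+cy$ of $W''$ lies in $W$, then pairing it with $W_0$ under $B_2$ gives $c=0$. Hence $W\cap W''$ is a hyperplane in $W_0$.
\end{proof}

\subsection{Exchanges ending at a given subspace}
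The next lemma holds at every place. Its proof over $\RR$ uses the link between common zeros and indices of inertia, a theme developed by Agrachev~\cite{Agr90}.

\begin{lemma}\label{lem:to}
Let $v$ be any place of $K$. Let $B\in\cA(K_v)$, and let $W'\in G_{j+1}(B)(K_v)$ satisfy~\eqref{eq:perp}. Then there are $g$ and $W$ with $(B,g,W,W')\in\cZ(K_v)$.
\end{lemma}

\begin{proof}
If $k=0$, any hyperplane $W$ of $W'$ will do. Let $k>0$, and fix a complement $V_0$ of $W'^\perp$ in $V$. For $b\in K_v^R$ write $b\cdot B$ for the corresponding combination of the forms. For $c\in\PP^{R-1}(K_v)$, let $c^\perp\subset K_v^R$ be the hyperplane defined by $c$, and put
\[
T_c=\{y\in V_0:(b\cdot B)(y,W')=0\text{ for all }b\in c^\perp\}.
\]
By~\eqref{eq:perp} and Lemma~\ref{lem:numerics},
\begin{equation}\label{eq:Tc}
\dim T_c\geq n-(j+4R)-(R-1)(j+1)>R^2(k+2).
\end{equation}

\emph{Step 1: reduction.} Suppose that, for some $c$, the forms $b\cdot B$ with $b\in c^\perp$ vanish on a subspace of $T_c$ with basis $y_1,\dots,y_k$. Choose $g$ so that these forms are spanned by the $B_a$ with $a\neq2$. The restrictions $\psi_l$ of $B_2(y_l,\cdot)$ to $W'$ are independent, because $V_0\cap W'^\perp=0$. So there are $w_i\in W'$ with $\psi_l(w_i)=-\frac12B_2(y_l,y_i)$. All the forms vanish on the span of the vectors $y_l+w_l$. Let $W$ be the sum of this span and a subspace of $\bigcap_l\ker\psi_l$ of dimension $j-k$. Then $W$ is isotropic of dimension $j$, and~\eqref{eq:Z} holds.

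\emph{Step 2: finite and complex places.} Take any $c$ and choose the $y_l$ one at a time. Each choice reduces the available dimension by at most $R$. By~\eqref{eq:Tc}, more than $2R^2$ variables remain at every stage, so Lemma~\ref{lem:quoted}(i) applies.

\emph{Step 3: the choice of $c$ at a real place.} We claim that there is $c$ such that no form $b\cdot B$ with $b\in c^\perp$ is positive definite on a subspace of $T_c$ of codimension at most $Rk$.

Suppose not. For each $c$, choose $b\in c^\perp$ and a subspace $E\subseteq V_0$ of codimension at most $Rk$ such that $b\cdot B$ is positive definite on $T_c\cap E$. By compactness of the unit sphere, this remains true for all $c'$ near $c$, with the same $E$ and with $b$ replaced by its orthogonal projection to $c'^\perp$. Refine the resulting open cover of $\PP^{R-1}(\RR)$ so that each point lies in at most $R$ of its members.

A partition of unity now gives a continuous function $b(c)\in c^\perp$ such that $b(c)\cdot B$ is positive definite on a subspace of $T_c$ of codimension at most $R^2k$. This subspace is non-zero by~\eqref{eq:Tc}, so $b(c)\neq0$. Thus $c\mapsto b(c)/|b(c)|$ is an even map from the sphere $S^{R-1}$ to itself, and so it has even degree. But it is homotopic to the identity, because $b(c)$ is orthogonal to $c$. This contradiction proves the claim.

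\emph{Step 4: the vectors at a real place.} Fix $c$ as in Step~3. Let $\mathbf q(y)\in c^\perp$ be defined by $b\cdot\mathbf q(y)=(b\cdot B)(y,y)$ for all $b\in c^\perp$. Call two vectors \emph{separated} if they are orthogonal for all these forms and for a fixed Euclidean inner product. Separation from a given vector imposes at most $R$ linear conditions.

Suppose that $y_1,\dots,y_l$ have been found, with $l<k$. Among the unit vectors of $T_c$ separated from all of them, let $y$ minimise $|\mathbf q(y)|$. Suppose that $b=\mathbf q(y)$ is non-zero. By Step~3 there is a unit vector $z\in T_c$, separated from $y_1,\dots,y_l$ and from $y$, with $b\cdot\mathbf q(z)\leq0$. Then
\[
\mathbf q\bigl(\sqrt{1-\varepsilon}\,y+\sqrt\varepsilon\,z\bigr)=(1-\varepsilon)b+\varepsilon\,\mathbf q(z)
\]
is shorter than $b$ for small $\varepsilon>0$, a contradiction. Hence $\mathbf q(y)=0$, and we take $y_{l+1}=y$.
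\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $0\leq j\leq r$. By Proposition~\ref{prop:model} and~\ref{F2}, there is a non-empty open set $\cP^\circ\subseteq\cP$ over which $\pi$ is smooth, $Z^\circ=Z\cap\cZ^\circ$ is non-empty and dense in each fibre $Z$, and $W$ satisfies~\eqref{eq:perp}. The set $\cZ'=\cZ^\circ\cap\pi^{-1}(\cP^\circ)$ is open and dense in $\cZ$.

Write $\cZ_B$ for the fibre of $\cZ$ over $B\in\cA$. By~\ref{F2} again, there is a non-empty open set $\cU_j\subseteq\cA$, defined over $\QQ$, on which the following hold:
\begin{enumerate}[label=(\alph*)]
\item $G_j(B)$, $G_{j+1}(B)$ and $\cZ_B$ are smooth;
\item $\cZ'\cap\cZ_B$ is dense in $\cZ_B$;
\item the subspaces $W'$ satisfying~\eqref{eq:perp} are dense in $G_{j+1}(B)$.
\end{enumerate}
Put $\cU=\bigcap_{j\leq r}\cU_j$, and let $B\in\cU(K)$. We show by induction on $j$ that $G_j(B)$ satisfies weak approximation for $j\leq r+1$. This is clear for $j=0$.

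Assume it for some $j\leq r$, and let $W'_v\in G_{j+1}(B)(K_v)$ be given for all $v$. Let $\Sigma$ be a finite set of places. We may assume that it contains the archimedean places and every finite place whose residue field has at most $(2\rho)^\rho$ elements.

Let $v\in\Sigma$. By (a), (c) and~\ref{F1}, we may move $W_v'$ slightly so that it satisfies~\eqref{eq:perp}. Lemma~\ref{lem:to} lifts it to a point
\[
z_v=(B,g_v,W_v,W'_v)\in\cZ_B(K_v).
\]
By (a), (b) and~\ref{F1}, we may move $z_v$ slightly so that it lies in $\cZ'$.

The variety $G_j(B)$ has points at every place, namely the hyperplanes of the $W_v'$. By the induction hypothesis and weak approximation for $\GL_R$, we can choose $g\in\GL_R(K)$ and $W\in G_j(B)(K)$ very close to $g_v$ and $W_v$ for all $v\in\Sigma$. Then $(B,g,W)\in\cP^\circ(K)$. Consider the fibre $Z$ above this point.

For $v\in\Sigma$, the smoothness of $\pi$ shows that $Z^\circ$ has a $K_v$-point close to $z_v$. For $v\notin\Sigma$, Lemma~\ref{lem:from} gives a $K_v$-point of $Z$, and~\ref{F1} moves it into $Z^\circ$. By Lemma~\ref{lem:exchange}, $Z^\circ$ is an open subset of the projectivisation of the variety $Y^\circ$ attached to the system~\eqref{eq:system}. This system is defined over $K$ and has large rank. Theorem~\ref{thm:circle} therefore gives $W'\in Z^\circ(K)$ close to $W_v'$ for every $v\in\Sigma$. Since $W'\in G_{j+1}(B)(K)$, the induction is complete.
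\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Choose $0<\delta\leq1$ with $8uR\delta^4\leq1$, and take $C>\max(8uR^2,2/\delta)$. We use induction on $j$, the case $j=0$ being trivial. Let $j\geq1$ and put $m=\lceil\delta j^{1/4}\rceil\leq j$. Regard each $B_a$ as a map $V\to V^\vee$.

The tuples $(x_1,\dots,x_m)\in V^m$ with
\[
B_1x_{i+1}=B_2x_i\qquad(1\leq i<m)
\]
form a vector space of dimension at least $n$. On it we impose the equations $B_a(x_i,x_l)=0$ for all $a,i,l$. There are at most $Rm^2$ of these, and
\[
uR^2m^4\leq8uR^2(\delta^4j+1)<Rj+C\leq n.
\]
By Lemma~\ref{lem:quoted}(i) there is a non-zero solution.

We extract from it an isotropic subspace $W$ of some dimension $e\in[1,m]$ such that
\begin{equation}\label{eq:krylov}
\dim(B_1W+B_2W)\leq e+\epsilon,\qquad\text{where }\epsilon=\begin{cases}1&\text{if }e=m,\\0&\text{if }e<m.\end{cases}
\end{equation}
If $x_1=0$, let $W$ be spanned by the first non-zero $x_i$, for which $B_1x_i=0$. If $x_1\neq0$, let $W$ be spanned by the longest independent initial segment $x_1,\dots,x_e$. Then $B_2x_i\in B_1W$ for $i<e$, and also for $i=e$ when $e<m$.

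By~\eqref{eq:krylov}, $W^\perp$ has codimension at most $(R-1)e+\epsilon$. The forms descend to $W^\perp/W$, and
\[
\dim W^\perp/W\geq R(j-e)+Cj^{3/4}-\epsilon\geq R(j-e)+C(j-e)^{3/4},
\]
because $C(j^{3/4}-(j-m)^{3/4})\geq\frac34Cmj^{-1/4}\geq1$. By induction $W^\perp/W$ has an isotropic subspace of dimension $j-e$, and we take its preimage.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
If $C'$ is large, then Theorem~\ref{thm:all} with $u=4$ and $j=r+1$ gives an $r$-plane at every finite and complex place. The hypothesis of Theorem~\ref{thm:main} also holds, and the corollary follows.
\end{proof}

\section{Why a square root remains}\label{sec:why}

For $R\geq3$ the term of order $\sqrt r$ in Theorem~\ref{thm:main} is not caused by the circle method. The system~\eqref{eq:system} has $N=(k+1)d-j$ variables and more than $\frac12(R-2)(k+1)^2$ equations. It can have a zero with Jacobian of full rank only if $N\geq\rho$, and this forces
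\[
d>\frac j{k+1}+\frac{(R-2)(k+1)}2\geq\sqrt{2(R-2)j}.
\]
Thus no choice of $k$, and no improvement of Theorem~\ref{thm:circle}, would allow exchanges of this kind to reach $n=Rr+o(\sqrt r)$. The remaining part of the Fano range calls for a different correspondence.

\end{document}
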